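\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\mathop{\mathrm{Ric}}\nolimits}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}

\title{Metrics with almost prescribed Ricci curvature on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a closed manifold of dimension at least~3 and $T$ a definite symmetric (0,2)-tensor field on $M$. If $T$ is positive-definite, assume that $M$ admits a metric of positive Ricci curvature. We prove that, for every $\epsilon>0$ and all sufficiently small $c>0$, there is a smooth Riemannian metric whose Ricci curvature equals $cT$ up to a relative error of $\epsilon$ at every point. Hence the equation $\Ric(g)=cT$ of Hamilton and DeTurck is solvable for a uniformly dense set of such $T$. We then show that the constant is unnecessary in the negative case: every negative-definite $T$ is a uniform limit of Ricci tensors.
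\end{abstract}

\section{Introduction and statement of the main result}

This paper determines which definite tensor fields on a closed manifold can be uniformly approximated by constant multiples of Ricci tensors. All of them can, provided the manifold carries one metric whose Ricci curvature has the correct sign. We begin with the background of the question.

The prescribed Ricci curvature problem asks for a Riemannian metric $g$ whose Ricci tensor is a given symmetric (0,2)-tensor field $T$. DeTurck~\cite{DT81} solved it locally for nondegenerate $T$. On a closed manifold, the size of $T$ matters: DeTurck and Koiso~\cite{DK84} showed that large multiples of a positive-definite $T$ are never Ricci tensors. Hamilton~\cite{H84} and DeTurck~\cite{DT85} proposed to treat the size as an unknown and to solve
\begin{align}\label{PRC}
\Ric(g)=cT
\end{align}
for a metric $g$ and a constant $c>0$. On the 2-sphere, this is possible for every positive-definite~$T$.

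In higher dimensions, the existence theorems for~\eqref{PRC} require $T$ to be special. Some apply near the Ricci tensor of a suitable model metric~\cite{H84,DT85,D03}. Yau's theorem~\cite{Y78} covers tensors that represent the first Chern class of a K\"ahler manifold. Other results assume a large symmetry group. Pulemotov~\cite{P16} solved~\eqref{PRC} for all nonzero invariant $T\ge0$ on compact homogeneous spaces with maximal isotropy, and showed that invariant solutions may fail to exist on other homogeneous spaces. For later work with symmetry, see~\cite{GP,BP,LW,BK}. Without restrictions on $T$, much less is known. Lohkamp~\cite{L94} proved that every manifold of dimension at least~3 has a metric of negative Ricci curvature, but his theorem does not say which tensors occur.

From now on, $M$ is a closed connected manifold of dimension $n\ge3$, and all metrics are smooth. Our main result is proved in Section~\ref{sec_main}.

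\begin{theorem}\label{thm_main}
Let $g_0$ be a Riemannian metric and $T$ a continuous symmetric (0,2)-tensor field on $M$. Suppose $\Ric(g_0)$ and $T$ are both positive-definite or both negative-definite. For every $\epsilon>0$, there is $c_0>0$ with the following property. Given $c\in(0,c_0)$, one can find a Riemannian metric $g$ such that
\begin{align}\label{approx}
|\Ric(g)(X,X)-cT(X,X)|\le\epsilon\,|cT(X,X)|,\qquad X\in TM.
\end{align}
Moreover, $g$ can be chosen isometric to a metric in any given $C^1$-neighbourhood of~$g_0$.
\end{theorem}

The tensor field $c^{-1}\Ric(g)$ is uniformly close to $T$, and equation~\eqref{PRC} holds exactly for it. Together with Lohkamp's theorem, this gives the following conclusion.

\begin{corollary}
If $M$ admits a metric of positive Ricci curvature, then the tensor fields $T$ for which~\eqref{PRC} has a smooth solution are $C^0$-dense among the positive-definite ones. On every $M$, they are $C^0$-dense among the negative-definite ones.
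\end{corollary}

The hypothesis in the first assertion is clearly necessary. Once it holds, no condition on a definite $T$ that is open in the uniform topology can obstruct~\eqref{PRC}. This contrasts with the problem for invariant metrics, where the obstruction in~\cite[Proposition~3.1]{P16} rules out open sets of invariant tensors, even on spheres; see~\cite[Section~3.8]{BP}. The last sentence of Theorem~\ref{thm_main} has a geometric meaning as well. Regard $\Ric(g)$ as a metric in its own right. As $g$ ranges over an arbitrarily small $C^1$-neighbourhood of the round metric on $\mathbb S^n$, the space $(\mathbb S^n,\Ric(g))$ realises every Riemannian geometry on $\mathbb S^n$ up to scale and an arbitrarily small bi-Lipschitz error. We do not decide whether~\eqref{PRC} is exactly solvable for every positive-definite $T$ on $\mathbb S^n$, and we obtain no control on the derivatives of the error in~\eqref{approx}.

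Section~\ref{sec_large} asks whether $c$ has to be small. The answer depends on the sign. For negative-definite $T$, Theorem~\ref{thm_neg} shows that any value of $c$ will do. For positive-definite $T$ on a spin manifold, large values are impossible.

\section{Proof of the main result}\label{sec_main}

We use convex integration, the method of Nash~\cite{N54}, Kuiper~\cite{K55} and Gromov~\cite{G86}. Aliouane, Rifford and Theilli\`ere~\cite{ART} have applied it to prescribe scalar curvature approximately. As in the work of Kazdan and Warner~\cite{KW75} on scalar curvature, we also move the prescribed object by a diffeomorphism $\psi$. Thus, we vary both $g$ and $\psi$ in the equation $\Ric(g)=c\psi^*T$.

The difficulty is that this equation is elliptic modulo diffeomorphisms; in particular, the Bianchi identity forces $\psi$ to be harmonic~\cite{H84,DK84}. Ellipticity normally excludes the oscillations on which convex integration depends. However, it ceases to be uniform when $\psi^*T$ is nearly singular with respect to $g$, and we work in that regime. First, we make $\Ric(g)$ nearly singular at every point (Lemmas~\ref{lem_umb} and~\ref{lem_sing}). Next, we fold a small multiple of $T$ until it is close to $\Ric(g)$ as measured by $g$ (Lemma~\ref{lem_fold}). The two tensors may still differ by a large factor in the nearly null directions. The key step, Lemma~\ref{lem_stage}, removes this discrepancy by volume-preserving shears.

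Let us fix notation. A \emph{form} is a continuous symmetric (0,2)-tensor field. We write $P[\Psi]=P(\Psi\cdot,\Psi\cdot)$ for a form $P$ and an endomorphism $\Psi$, and $\xi\zeta=\frac12(\xi\otimes\zeta+\zeta\otimes\xi)$ for covectors. Given positive-definite forms $P$ and $P'$, set
\begin{align*}
D(P,P')=\inf\{t>0\,|\,e^{-t}\psi^*P'\le P\le e^t\psi^*P'~\mbox{for some diffeomorphism}~\psi\}.
\end{align*}
The function $D$ is symmetric and satisfies the triangle inequality.

Throughout this section, $g_0$ is a metric with definite Ricci curvature and scalar curvature $S(g_0)$. For any metric $g$, put
\begin{align*}
\rho(g)=\pm\Ric(g),\qquad \hat g=|S(g_0)|\,g,
\end{align*}
with the sign fixed so that $\rho(g_0)>0$. In statements about $g$, traces, eigenvalues and pointwise Hilbert--Schmidt norms refer to $\hat g$. In particular, $\rho(g_0)$ has trace~1. Its least eigenvalue is a continuous function $\ell_0:M\to(0,\frac1n]$. The letter $C$ and the symbol $O(\cdot)$ indicate constants depending only on $n$. We will deduce Theorem~\ref{thm_main} from a pointwise criterion.

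\begin{proposition}\label{prop_main}
Let $N=4^{n^2-1}$. For every $\epsilon>0$, there is $\delta>0$ depending only on $n$ and $\epsilon$ with the following property. If a positive-definite form $P$ satisfies
\begin{align}\label{small}
|P|_{\hat g_0}\le\delta\ell_0^N
\end{align}
on $M$, then every $C^1$-neighbourhood of $g_0$ contains a metric $g$ such that $\rho(g)>0$ and $D(\rho(g),P)<\epsilon$.
\end{proposition}

Our constructions are localised as follows. Suppose we are given a metric $g$, finitely many forms and continuous functions, and a small number $\tau>0$. A \emph{$\tau$-fine cover} consists of finitely many contractible open sets $U_\alpha$ covering $M$, points $p_\alpha\in U_\alpha$, and coordinates on each $U_\alpha$, subject to two requirements:
\begin{enumerate}
\item
The metric $\hat g$ is Euclidean at $p_\alpha$. In the coordinates on $U_\alpha$, it and all the given objects differ from their values at $p_\alpha$ by less than $\tau$.
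\item
The sets $U_\alpha$ fall into $n+1$ classes, each consisting of pairwise disjoint sets.
\end{enumerate}
The open stars of the vertices in the barycentric subdivision of a sufficiently fine triangulation provide such a cover. We are free to rotate the coordinates. Choose $\chi_\alpha\in C_c^\infty(U_\alpha)$ with $\sum\chi_\alpha^2=1$.

Inside $U_\alpha$, we do linear algebra in the Euclidean metric $I$, which agrees with $\hat g$ up to $O(\tau)$. Each cover will be used for at most $2n$ consecutive operations in every $U_\alpha$. The sets of one class are treated simultaneously, and the classes are treated in turn. The number of rounds is therefore bounded in terms of $n$, and our constants do not depend on the cover.

Fix $U=U_\alpha$ and a linear function $x$ of the coordinates with $\xi=dx\ne0$. Let $\Lambda_\xi$ be the space of symmetric matrices $B$ such that
\begin{align*}
B\xi=\tfrac12(\tr B)\,\xi.
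\end{align*}
Its elements are the matrices $B_0+(\tr B_0)\xi^2/|\xi|^2$ with $B_0\xi=0$. Thus, $\Lambda_\xi$ has dimension $\frac{n(n-1)}2\ge3$ and does not contain $I$. A \emph{loop} is a compactly supported continuous function of $(p,\theta)\in U\times\mathbb R/2\pi\mathbb Z$ with mean zero in $\theta$. For a loop $B$, write $B_\lambda(p)=B(p,\lambda x(p))$. The first lemma records two standard corrugations.

\begin{lemma}\label{lem_osc}
Let $\eta>0$.
\begin{enumerate}
\item
Suppose $\hat g$ is within $2\tau$ of $I$ on $U$, and $B$ is a loop with values in $\Lambda_\xi$. For all large $\lambda$, there is a metric $g'$, equal to $g$ outside $U$, such that $\|g'-g\|_{C^1}<\eta$ and
\begin{align*}
|\rho(g')-\rho(g)-B_\lambda|\le C\tau|B_\lambda|+\eta.
\end{align*}
\item
Suppose $P$ is a form and $V$ is a loop of vectors with $1+\xi(V)>0$. For all large $\lambda$, there is a diffeomorphism $\psi$ of $M$, equal to the identity outside $U$, such that
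\begin{align*}
|\psi^*P-P[I+V_\lambda\otimes\xi]|<\eta.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first any smooth loop $B$ of symmetric matrices. Let $H$ be the loop with $\partial_\theta^2H=\mp2B/|\xi|_g^2$, and put $g'=g+\lambda^{-2}H_\lambda$. Then $g'\to g$ in $C^1$ as $\lambda\to\infty$. The second derivatives of the metric enter $\Ric_{ij}$ through
\begin{align*}
\tfrac12g^{kl}(\partial_i\partial_kg_{jl}+\partial_j\partial_kg_{il}-\partial_k\partial_lg_{ij}-\partial_i\partial_jg_{kl}).
\end{align*}
Therefore,
\begin{align*}
\rho(g')-\rho(g)=B_\lambda-\frac2{|\xi|_g^2}\,\xi\Big(B_\lambda(\nabla^gx,\cdot)-\frac12(\tr_gB_\lambda)\xi\Big)+o(1).
\end{align*}
The middle term depends only on the conformal class of $g$. It vanishes if $g$ is Euclidean and $B\in\Lambda_\xi$. The first assertion follows by applying this formula to a smooth loop uniformly close to the given one.

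For the second assertion, we may likewise assume $V$ is smooth. Let $W$ be the loop with $\partial_\theta W=V$, and put $\psi(p)=p+\lambda^{-1}W_\lambda(p)$. Then $d\psi=I+V_\lambda\otimes\xi+o(1)$, which is invertible for large $\lambda$. So $\psi$ is a covering map of $M$ homotopic to the identity, hence a diffeomorphism. It tends to the identity uniformly, and the estimate follows.
\end{proof}

We always apply this lemma with $\eta$ negligible compared to all previously chosen quantities. In particular, each new metric is as $C^1$-close to its predecessor as we like. The forms we construct stay bounded as $\eta\to0$, and the inequalities we prove hold with room to spare. So, while using one cover, we may compute with the metric $\hat g$ for which it was chosen.

Our first task is to keep the Ricci curvature away from multiples of the metric. Denote the trace-free part of a form $h$ by $h^\circ$.

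\begin{lemma}\label{lem_umb}
There is $a_0>0$ depending only on $n$ such that every $C^1$-neighbourhood of $g_0$ contains a metric $g$ for which $h=\rho(g)$ satisfies
\begin{align*}
h>\tfrac12\ell_0\hat g,\qquad |h|<2,\qquad |h^\circ|>a_0.
\end{align*}
\end{lemma}

\begin{proof}
The 2-jets of metrics with vanishing trace-free Ricci tensor form a submanifold of codimension $\frac{n(n+1)}2-1>n$. By Thom's transversality theorem, an arbitrarily $C^2$-small perturbation of $g_0$ makes $h^\circ$ nowhere zero.

Put $\kappa=\frac1{4(n+1)\sqrt n}$, and suppose $|h^\circ|>d$ for a constant $d>0$. We claim that an arbitrarily $C^1$-small change of the metric replaces $h$ by a form $h'$ such that
\begin{align}\label{amplify}
|h'^\circ|>d\sqrt{1+\kappa^2},\qquad |h'-h|\le Cd,\qquad h'=h~\mbox{where}~|h^\circ|>2d.
\end{align}
Take a $\tau$-fine cover for $h$. We operate only in those $U_\alpha$ where $|h^\circ(p_\alpha)|\le\frac32d$. Rotate the coordinates so that $|h^\circ_{11}(p_\alpha)|\ge d/\sqrt n$, and set $\xi=dx^1$. The operation below changes $h^\circ$ by at most $\kappa d+o(1)$ as $\tau\to0$. Thus, when the turn of $U_\alpha$ comes, the current $h^\circ_{11}$ is still nowhere zero on it.

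The matrix $I+(n-2)\xi^2$ lies in $\Lambda_\xi$, and its scalar product with $h^\circ$ is $(n-2)h^\circ_{11}$. Hence the elements of $\Lambda_\xi$ orthogonal to the current $h^\circ$ form a vector bundle of rank at least~2 over $U_\alpha$. Since $U_\alpha$ is contractible and $I\notin\Lambda_\xi$, this bundle has sections $B_1,B_2$ with orthonormal trace-free parts. Apply Lemma~\ref{lem_osc} to the loop
\begin{align*}
B=\kappa d\chi_\alpha(B_1\cos\theta+B_2\sin\theta).
\end{align*}
This increases $|h^\circ|^2$ by $\kappa^2d^2\chi_\alpha^2+o(1)$. At points where initially $|h^\circ|\le\frac54d$, all the $U_\alpha$ take part, and the total increase is $\kappa^2d^2+o(1)$. Elsewhere, $|h^\circ|^2$ stays above $\frac{25}{16}d^2-o(1)$. This proves~\eqref{amplify}.

Apply the claim with $d=a_0(1+\kappa^2)^{-j/2}$ for $j=J,J-1,\ldots,1$, where $J$ is large. We end up with $|h^\circ|>a_0$. At points where initially $|h^\circ|>3a_0$, the form $h$ never changes. At the other points, it stays within $Ca_0$ of $\hat g/n$, because the changes are bounded by a geometric series. The lemma follows if $a_0$ is small.
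\end{proof}

Next, we push the Ricci curvature to the boundary of the positive cone.

\begin{lemma}\label{lem_sing}
There are $b>a>0$ depending only on $n$ with the following property. Let $\mu$ be a positive continuous function with $\mu^2\le\ell_0/2$. Every $C^1$-neighbourhood of $g_0$ contains a metric $g$ such that
\begin{align*}
|\rho(g)-A-\mu^2\hat g|<\frac{\mu^2}{4n},\qquad a<|A|<b,
\end{align*}
for some positive-semidefinite form $A$ that is singular at every point.
\end{lemma}

\begin{proof}
Start with $g$ and $h$ from Lemma~\ref{lem_umb}. Let $\ell>\mu^2$ be the least eigenvalue of $h$, and put $A=h-\ell\hat g$. We will modify $g$ and $A$, keeping $h$ and $\ell$ fixed. Initially,
\begin{align}\label{initial}
\rho(g)-A=\ell\hat g,\qquad \langle A,h^\circ\rangle=|h^\circ|^2>a_0^2.
\end{align}

Take a $\tau$-fine cover for $h$. Rotate the coordinates in $U_\alpha$ so that the trace-free matrix $h^\circ(p_\alpha)$ has zero diagonal. For $j=1,\ldots,n$ in turn, perform the following operation. Set
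\begin{align*}
\xi=dx^j,\qquad G=I+(n-2)\xi^2,\qquad s=\frac{\chi_\alpha^2(\ell-\mu^2)}{2n-2}.
\end{align*}
The trace-free symmetric matrices annihilating $\xi$ form a space of dimension at least~2. Choose a unit element $E$ of it orthogonal to $h^\circ(p_\alpha)$. Both $E$ and $G$ lie in $\Lambda_\xi$ and are orthogonal to $h^\circ(p_\alpha)$.

For a symmetric matrix $Y$, let $m(Y)$ be its least eigenvalue relative to $G$. Then $Y-m(Y)G$ is positive-semidefinite and singular. The function $m$ is concave, positively homogeneous and Lipschitz. Also, $m(A)=0$ and $m(\pm E)\le-1/C$. Consequently,
\begin{align*}
F(p,r)=-\frac1{2\pi}\int_0^{2\pi}m(A(p)+rE\cos\theta)\,d\theta
\end{align*}
is convex and even in $r$, vanishes at $r=0$, and is at least $|r|/C-C|A|$. It is nondecreasing for $r\ge0$, so the equation
\begin{align*}
F(p,r)+\tau r=s(p)
\end{align*}
has a unique solution $r(p)\ge0$. This solution is continuous, vanishes where $s$ does, and satisfies $r\le C(1+|A|)$. Define
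\begin{align*}
\tilde A(p,\theta)=A+rE\cos\theta-m(A+rE\cos\theta)G.
\end{align*}
The mean of $\tilde A$ is $A+(s-\tau r)G$. Subtracting this mean from $\tilde A$ gives a loop $B$ with values in $\Lambda_\xi$. Apply Lemma~\ref{lem_osc} to $B$, and replace $A$ by $\tilde A(p,\lambda x^j(p))$ with the same $\lambda$.

The new $A$ is positive-semidefinite and singular, and its norm is at most $C(1+|A|)$ in terms of the old one. Hence $|A|$ remains below a constant $b$ through all the rounds. The operation changes $\rho(g)-A$ by $-sG+O(\tau)$ and $\langle A,h^\circ\rangle$ by $O(\tau)$. The sum of $sG$ over $j$ is $\chi_\alpha^2(\ell-\mu^2)I$. By~\eqref{initial}, we finish with
\begin{align*}
\rho(g)-A=\mu^2\hat g+O(\tau),\qquad \langle A,h^\circ\rangle>a_0^2-C\tau.
\end{align*}
For small $\tau$, the lemma follows with $a=a_0^2/4$.
\end{proof}

The next lemma is a version of the Nash--Kuiper construction for diffeomorphisms. The null direction of $A$ takes the place of the missing codimension.

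\begin{lemma}\label{lem_fold}
Let $g$ be a metric and $A$ a positive-semidefinite, everywhere singular form with $|A|<b$. Suppose $P$ is a positive-definite form and $\max|P|$ is sufficiently small in terms of $n$. Then there is a diffeomorphism $\psi$ such that
\begin{align*}
|\psi^*P-A|\le C|P|^{1/N}
\end{align*}
at every point.
\end{lemma}

\begin{proof}
Take a $\tau$-fine cover for $A$ and $|P|$ with $\tau<\frac14\min|P|$. Rotate the coordinates so that
\begin{align*}
A(p_\alpha)=\sum_{j=1}^{n-1}a_{\alpha j}^2(dx^j)^2.
\end{align*}
The forms $\chi_\alpha^2a_{\alpha j}^2(dx^j)^2$ add up to $A+O(\tau)$. Arrange them in $n^2-1$ rounds, each consisting of forms with disjoint supports. Let $A_l$ be the sum over the first $l$ rounds. Starting with $P_0=P$, we construct pullbacks $P_l$ of $P$ such that
\begin{align}\label{fold_ind}
|P_l-A_l|\le C|P|^{4^{-l}}.
\end{align}
The case $l=n^2-1$ is the assertion of the lemma.

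Suppose $P_l$ is given, and consider a term $r^2\xi^2$ of the next round, with $r=\chi_\alpha a_{\alpha j}$ and $\xi=dx^j$. On $U_\alpha$, we have $A_l(\partial_n,\partial_n)\le C\tau$. Thus,
\begin{align*}
P_l(\partial_n,\partial_n)\le m^2,\qquad\mbox{where}\qquad m=C|P(p_\alpha)|^{4^{-l}/2}<\tfrac14.
\end{align*}
It suffices to find a diffeomorphism supported in $U_\alpha$ that pulls $P_l$ back to $P_l+r^2\xi^2+O(\sqrt m)$.

Let $L$ be the symmetric operator on $\ker\xi$ representing the restriction of $P_l$. Choose a continuous function $\phi:[0,\infty)\to[0,1]$ equal to~1 on $[0,\frac m2]$ and to~0 on $[m,\infty)$. The vector $\partial_n$ lies in $\ker\xi$, and
\begin{align*}
|\partial_n-\phi(L)\partial_n|^2\le\frac2mP_l(\partial_n,\partial_n)\le2m<1.
\end{align*}
So we may normalise $\phi(L)\partial_n$ to a continuous vector field $u$ with $P_l(u,u)=1$. It is a combination of eigenvectors of $L$ with eigenvalues at most $m$, whence $|Lu|^2\le m$. Let $v$ be the $P_l$-unit normal to $\ker\xi$ with $\xi(v)>0$. Then
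\begin{align*}
P_lu=X_0\xi+O(\sqrt m),\qquad P_lv=Y_0\xi,
\end{align*}
where $X_0=P_l(u,\partial_j)$ and $Y_0=1/\xi(v)$ are continuous and bounded by $C$. For bounded $X$ and any $Y$, the vector $V=(X-X_0)u+(Y-Y_0)v$ satisfies $1+\xi(V)=Y/Y_0$ and
\begin{align}\label{fold_id}
P_l[I+V\otimes\xi]=P_l+(X^2+Y^2-X_0^2-Y_0^2)\xi^2+O(\sqrt m).
\end{align}

We now choose $X$ and $Y$ as functions of $(p,\theta)$. Put $R=\sqrt{X_0^2+r^2}$. Consider the function of $\theta$ equal to $R$ on $[0,\pi(1+X_0/R)]$ and to $-R$ on the rest of the circle; it is zero if $R=0$. This function has mean $X_0$ and depends continuously on $p$ in $L^1$. Let $X$ be its convolution in $\theta$ with a continuous probability density supported in $[-\eta,\eta]$. Then $X$ is continuous, $|X|\le R$, and $|X|=R$ outside a set of $\theta$ of measure at most $4\eta$.

The function $\sqrt{Y_0^2+R^2-X^2}$ is positive, and its mean tends to $Y_0$ uniformly on the support of $\chi_\alpha$ as $\eta\to0$. Rescale it, at each $p$, to a function $Y$ with mean exactly $Y_0$. For small $\eta$,
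\begin{align*}
|X^2+Y^2-X_0^2-Y_0^2-r^2|\le\sqrt m.
\end{align*}
Where $r=0$, we have $X=X_0$ and $Y=Y_0$. Thus, $V$ is a loop with $1+\xi(V)>0$. Formula~\eqref{fold_id} and Lemma~\ref{lem_osc} provide the required diffeomorphism, and~\eqref{fold_ind} follows for $l+1$.
\end{proof}

The last two lemmas will produce a metric $g$ and a positive-definite form $P$ with
\begin{align}\label{defect}
|\rho(g)-P-\mu^2\hat g|<\frac{\mu^2}{2n}.
\end{align}
The least eigenvalue of $P$ may be much smaller than $\mu^2$. We now show how to decrease $\mu$ while almost preserving both the isometry class of $P$ and its determinant. Set $\beta=4^{-n-1}$.

\begin{lemma}\label{lem_stage}
There is $\mu_0>0$ depending only on $n$ with the following property. Suppose a metric $g$, a positive-definite form $P$ and a continuous function $\mu:M\to(0,\mu_0]$ satisfy~\eqref{defect} and $\frac a4\le|P|\le2b$. Then there exist a metric $g'$, arbitrarily $C^1$-close to $g$, and a positive-definite form $P'$ such that $(g',P',\frac\mu2)$ satisfies~\eqref{defect} and
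\begin{align*}
|P'-P|\le C\mu,\qquad D(P',P)\le C\max\mu^\beta,\qquad \frac{\det P'}{\det P}\ge1-C\mu^\beta.
\end{align*}
\end{lemma}

\begin{proof}
Put $R=\rho(g)-P-\frac14\mu^2\hat g$. We must decrease $\rho(g)-P$ by approximately $R$. Take a $\tau$-fine cover for $P$, $R$ and $\mu$ with $\tau<\min\mu^3$. A subscript $\alpha$ on these objects denotes the value at $p_\alpha$.

\smallskip
\emph{Step 1: decomposition of $R_\alpha$.}
The intervals $(\sigma^4,\sigma)$ with $\sigma=\mu_\alpha^{4^{-j}}$ and $j=1,\ldots,n+1$ are disjoint. One of them contains no eigenvalue of $P_\alpha$. Fix the corresponding $\sigma$, noting that
\begin{align*}
\mu_\alpha\le\sigma^4,\qquad\sigma\le\mu_\alpha^\beta.
\end{align*}
Let $K$ be the sum of the eigenspaces of $P_\alpha$ with eigenvalues at most $\sigma^4$. The eigenvalues on $K^\perp$ are at least $\sigma$. Since $|P|\ge\frac a4$, we have $K^\perp\ne0$ if $\mu_0$ is small. We claim that
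\begin{align}\label{decomp}
R_\alpha=\sum_jr_j^2\Big(\frac{k_j-e_j}2\Big)^2+P_\alpha Y_\alpha P_\alpha,\qquad |r_j|\le C\mu_\alpha,\qquad |Y_\alpha|\le\frac{C\mu_\alpha^2}{\sigma^2}.
\end{align}
Here, $Y_\alpha$ is symmetric, the sum has at most $2n$ terms, each $k_j$ is a unit vector in $K$, and each $e_j$ is a unit eigenvector of $P_\alpha$ in $K^\perp$.

Any symmetric matrix of size $O(\mu_\alpha^2)$ that annihilates $K$ has the form of the last term. This settles the case $K=0$. Otherwise, let $(e_i)$ be an orthonormal eigenbasis of $K^\perp$. Write the $K$-component of $R_\alpha e_i$ as $-q_ik_i$, with $k_i\in K$ a unit vector and $q_i\ge0$. By~\eqref{defect}, $q_i\le\frac{\mu_\alpha^2}{2n}$. The matrix
\begin{align*}
R_\alpha-\sum_iq_i(k_i-e_i)^2
\end{align*}
preserves $K$ and $K^\perp$. Its restriction to $K$ is at least $(\frac34-\frac1{2n}-\frac{n-1}{2n})\mu_\alpha^2>0$. Diagonalise this restriction and use the identity
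\begin{align*}
k^2=\tfrac12(k-e_1)^2+\tfrac12(k+e_1)^2-e_1^2
\end{align*}
for each unit eigenvector $k$. This proves~\eqref{decomp}.

\smallskip
\emph{Step 2: removal of one square.}
Consider a term of the sum in~\eqref{decomp}. Drop its index, and set
\begin{align*}
r=\chi_\alpha r_j,\qquad \nu=k+e,\qquad \xi=\tfrac12(k+e).
\end{align*}
We regard $\nu$ as a constant vector and $\xi=dx$ as a constant covector, so that $\xi(\nu)=1$. In this step, $g$ and $P$ denote the current metric and form. Each operation will change $P$ by $O(\mu)$, so we may assume $P=P_\alpha+O(\mu)$ on $U_\alpha$. If $s\ge\sigma$ is the eigenvalue of $e$, then
\begin{align*}
P(k,k)=O(\sigma^4),\qquad P\nu=se+O(\sigma^4).
\end{align*}

Let $w$ be the $P$-shortest vector with $\xi(w)=1$. Then $Pw=t\xi$, where $t=P(w,w)\le P(2k,2k)=O(\sigma^4)$. Define
\begin{align*}
Z=\frac1{P(\nu,\nu)-t},\qquad z=Z(\nu-w),\qquad\gamma=Pz,\qquad\zeta=\xi-\gamma.
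\end{align*}
We have $1/Z=s+O(\sigma^4)$, so $0<Z\le2/\sigma$. Furthermore,
\begin{align*}
\xi(z)=0,\qquad\gamma(\nu)=1,\qquad\gamma(z)=Z,\qquad\gamma=e+O(\sigma^3).
\end{align*}
Consequently,
\begin{align}\label{zeta}
\zeta(\nu)=0,\qquad\zeta=\tfrac12(k-e)+O(\sigma^3).
\end{align}

The bundle $\ker\xi\cap\ker\gamma$ has rank $n-2\ge1$ over the contractible set $U_\alpha$. Choose a continuous section $u$ with $P(u,u)=1$, and put $\omega=Pu$. Then $|\omega|\le C$. The vector $u$ is $P$-orthogonal to $w$ and $z$, so $\omega(\nu)=0$. The Cauchy--Schwarz inequality gives $\omega(k)=O(\sigma^2)$. Since $\frac12(k-e)=k-\frac12\nu$, it follows from~\eqref{zeta} that $\langle\omega,\zeta\rangle=O(\sigma^2)$.

Introduce the scalar loops
\begin{align*}
f=\sqrt2\,r\cos\theta=O(\mu),\qquad y=\frac{2f\langle\omega,\zeta\rangle+(f^2-r^2)|\zeta|^2}{|\xi|^2+|\zeta|^2}=O(\mu\sigma^2),
\end{align*}
and the loops
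\begin{align*}
B=2f\omega\zeta+(f^2-r^2)\zeta^2+y(\xi^2-\zeta^2),\qquad V=fu+yz.
\end{align*}
The covectors $\omega$ and $\zeta$ are orthogonal to $\xi$, so $B\xi=y|\xi|^2\xi$. The definition of $y$ gives $\tr B=2y|\xi|^2$. Therefore, $B$ takes values in $\Lambda_\xi$. Also, $\xi(V)=0$. Both parts of Lemma~\ref{lem_osc} are thus applicable.

Set
\begin{align*}
\Phi=I+V\otimes\xi,\qquad\Gamma=I-(fu+\tfrac12yz)\otimes\gamma.
\end{align*}
Using $\gamma(V)=yZ$, we find $\Gamma\Phi=I+u\otimes\pi_1+z\otimes\pi_2$, where
\begin{align*}
\pi_1&=f\zeta-fyZ\xi=f\zeta+O(\mu^2\sigma),\\
\pi_2&=y(\xi-\tfrac12\gamma)-\tfrac12y^2Z\xi=y(\xi-\tfrac12\gamma)+O(\mu^2\sigma^3).
\end{align*}
Because $P(u,z)=0$ and $2\gamma\xi-\gamma^2=\xi^2-\zeta^2$, this yields
\begin{align}\label{key}
P[\Gamma\Phi]&=P+2\omega\pi_1+\pi_1^2+2\gamma\pi_2+Z\pi_2^2\notag\\
&=P+2f\omega\zeta+f^2\zeta^2+y(\xi^2-\zeta^2)+O(\mu^2\sigma)\notag\\
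&=P+B+r^2\zeta^2+O(\mu^2\sigma).
\end{align}
For large $\lambda$, replace $g$ by the metric that Lemma~\ref{lem_osc} associates with $B$. Replace $P$ by $P[\Gamma\Phi]$ evaluated at $\theta=\lambda x(p)$. By~\eqref{zeta} and~\eqref{key}, the form $P$ changes by $O(\mu)$, and $\rho(g)-P$ changes by
\begin{align}\label{gain}
-r^2\Big(\frac{k-e}2\Big)^2+O(\mu^2\sigma).
\end{align}

It remains to compare the new form with the old one. The operator norm of $\Gamma-I$ \emph{with respect to $P$} is at most
\begin{align*}
\big(|f|+|y|\sqrt Z\big)\sqrt Z\le C\mu\sigma^{-1/2}\le C\sigma.
\end{align*}
Hence
\begin{align*}
(1-C\sigma)P[\Phi]\le P[\Gamma\Phi]\le(1+C\sigma)P[\Phi].
\end{align*}
Since $\det\Phi=1$, the determinant of $P$ changes by a factor of $1+O(\sigma)$. By compactness, $P[\Phi]$ has a positive lower bound independent of $\lambda$. The second part of Lemma~\ref{lem_osc}, with $\eta$ small compared to $\sigma$ times this bound, shows that the $D$-distance between the new form and the old one is at most $C\sigma$.

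\smallskip
\emph{Step 3: conclusion.}
Perform Step~2 for all the terms in all the $U_\alpha$. Call the results $g'$ and $\tilde P$. Regarding $Y_\alpha$ as a contravariant tensor, put
\begin{align*}
Y=\sum_\alpha\chi_\alpha^2Y_\alpha,\qquad P'=\tilde P+\tilde PY\tilde P.
\end{align*}
For every vector $X$, we have
\begin{align*}
|Y(\tilde PX,\tilde PX)|\le|Y|\,|\tilde P|\,\tilde P(X,X)\le C\mu\tilde P(X,X).
\end{align*}
Together with Step~2, this proves the positivity of $P'$ and the three estimates in the lemma. Moreover, $\tilde PY_\alpha\tilde P=P_\alpha Y_\alpha P_\alpha+O(\mu^3\sigma^{-2})$ on $U_\alpha$. Combining this with~\eqref{decomp} and~\eqref{gain}, we obtain
\begin{align*}
\rho(g')-P'=\rho(g)-P-\sum_\alpha\chi_\alpha^2R_\alpha+O(\mu^{2+\beta})=\tfrac14\mu^2\hat g+O(\mu^{2+\beta}),
\end{align*}
where $g$ and $P$ are again the original metric and form. If $\mu_0$ is small, then $(g',P',\frac\mu2)$ satisfies~\eqref{defect}.
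\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_main}.]
Put $\mu=\delta_1\sqrt{\ell_0}$, where $\delta_1>0$ is small in terms of $n$ and $\epsilon$. Lemma~\ref{lem_sing} gives a metric $g_1$ close to $g_0$ and a form $A$. By Lemma~\ref{lem_fold} and~\eqref{small}, some pullback $P_1$ of $P$ satisfies
\begin{align*}
|P_1-A|\le C\delta^{1/N}\ell_0<\frac{\mu^2}{4n},
\end{align*}
provided $\delta$ is small in terms of $n$ and $\delta_1$. Thus, $(g_1,P_1,\mu)$ satisfies~\eqref{defect}.

Apply Lemma~\ref{lem_stage} repeatedly to obtain triples $(g_i,P_i,2^{1-i}\mu)$ satisfying~\eqref{defect}. We keep all the $g_i$ close to $g_1$ and inside the given neighbourhood of $g_0$. Summing geometric series, we find
\begin{align*}
|P_i-P_1|\le C\delta_1,\qquad D(P_i,P)\le C\delta_1^\beta<\frac\epsilon2,\qquad\det P_i\ge\frac12\det P_1
\end{align*}
when $\delta_1$ is small. The first inequality ensures $\frac a4\le|P_i|\le2b$, so the process continues indefinitely. The first and the third show that the least eigenvalue of $P_i$ has a positive lower bound independent of $i$. On the other hand, $\rho(g_i)-P_i$ tends to zero uniformly. For large $i$, we conclude that $\rho(g_i)>0$ and $D(\rho(g_i),P_i)<\frac\epsilon2$. The smooth metric $g=g_i$ has the required properties.
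\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}.]
Apply Proposition~\ref{prop_main} with $\log(1+\epsilon)$ in place of $\epsilon$. The positive-definite form $P=\pm cT$ satisfies~\eqref{small} for all $c$ below some $c_0>0$. We obtain a metric $g'$ in the given neighbourhood of $g_0$ and a diffeomorphism $\psi$ such that
\begin{align*}
(1+\epsilon)^{-1}\psi^*P\le\rho(g')\le(1+\epsilon)\psi^*P.
\end{align*}
The metric $g=(\psi^{-1})^*g'$ satisfies~\eqref{approx}.
\end{proof}

\begin{remark}
Theorem~\ref{thm_main} fails in dimension~2. There, inequality~\eqref{approx} and the Gauss--Bonnet theorem force $2\pi|\chi(M)|$ to lie between $1-\epsilon$ and $1+\epsilon$ times the area of $(M,\pm cT)$. So $c$ cannot be arbitrarily small.
\end{remark}

\begin{remark}
The proof does not cover tensors of mixed signature. Definiteness is needed to produce the unit vectors $u$ and $v$ in Lemma~\ref{lem_fold} and the vector $u$ in Lemma~\ref{lem_stage}.
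\end{remark}

\section{What if $c$ is not small?}\label{sec_large}

Condition~\eqref{small} is pointwise, and the number $\delta$ in it does not depend on $g_0$. One may therefore try to meet it by enlarging $\rho(g_0)$ rather than by shrinking $T$. This succeeds in the negative case.

We will use the following consequence of Lohkamp's extension theorem~\cite[Theorem~E]{L94}. If $F\subset M$ is closed and a metric of negative Ricci curvature is given on a neighbourhood of $F$, then there is a metric on $M$ that agrees with it on $F$ and has negative Ricci curvature on $M\setminus F$.

\begin{theorem}\label{thm_neg}
Let $T$ be a continuous negative-definite symmetric (0,2)-tensor field on $M$. For every $\epsilon>0$, there is a Riemannian metric $g$ such that
\begin{align*}
(1+\epsilon)T\le\Ric(g)\le(1-\epsilon)T.
\end{align*}
Consequently, the uniform closure of the set of negative-definite Ricci tensors on $M$ consists of all the continuous negative-semidefinite symmetric (0,2)-tensor fields.
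\end{theorem}

\begin{proof}
Put $P=-T$, and let $\delta$ be the number that Proposition~\ref{prop_main} assigns to $\log(1+\epsilon)$. Fix a chart whose image is the ball of radius~3 in $\mathbb R^n$. Denote by $\Omega_r\subset M$ the concentric open ball of radius $r$, and set $F=M\setminus\Omega_1$. There are radial diffeomorphisms $\phi_\eta$ of $M$, for $0<\eta<1$, such that $\phi_\eta$ is multiplication by $\eta$ on $\Omega_1$, is the identity outside $\Omega_2$, and has derivative bounded independently of $\eta$. We will choose $g_0$ and $\eta$ so that $\phi_\eta^*P$ satisfies~\eqref{small}.

Take a positive Morse function $x$ on $M$. After composing it with a diffeomorphism, we may assume its critical points lie in $\Omega_{1/2}$. Near $F$, choose a metric $k$ with $|dx|_k=1$. Write $k=dx^2+k_\perp$, and set
\begin{align*}
k_L=dx^2+e^{2Lx}k_\perp,\qquad L\ge1.
\end{align*}
The shape operator of a level set of $x$ in this metric is $LI+W$, with $W$ independent of $L$. The induced metric on the level set is $e^{2Lx}$ times a fixed one. The Riccati, Gauss and Codazzi equations therefore give
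\begin{align*}
|\Ric(k_L)+(n-1)L^2k_L|_{k_L}\le C_1L
\end{align*}
on $F$, with $C_1$ independent of $L$. For large $L$, Lohkamp's theorem provides a metric $g_0$ of negative Ricci curvature on $M$ that coincides with $k_L$ on $F$.

On $F$, we have $\ell_0\ge\frac1{2n}$ and $\hat g_0\ge L^2k$ when $L$ is large. Thus, $|\phi_\eta^*P|_{\hat g_0}\le C_2L^{-2}$ on $F$, with $C_2$ independent of $L$ and $\eta$. Fix $L$ so large that $\phi_\eta^*P$ satisfies~\eqref{small} on $F$ for all $\eta$. This also fixes $g_0$. On $\Omega_1$, the form $\phi_\eta^*P$ tends to zero uniformly as $\eta\to0$. Hence it satisfies~\eqref{small} everywhere for small $\eta$.

Proposition~\ref{prop_main} now yields a metric $g'$ with
\begin{align*}
D(-\Ric(g'),P)=D(-\Ric(g'),\phi_\eta^*P)<\log(1+\epsilon).
\end{align*}
A pullback of $g'$ satisfies the required inequalities. The last assertion follows because negative-semidefinite forms are uniform limits of negative-definite ones.
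\end{proof}

Theorem~\ref{thm_neg} has no counterpart for positive-definite $T$ on spin manifolds, such as spheres. This follows from the twisted Dirac operator argument of Gromov and Lawson~\cite{GL80}, which we recall for completeness.

\begin{proposition}
Suppose $M$ is spin and $T$ is positive-definite. For all sufficiently large $c$, no Riemannian metric $g$ satisfies $\Ric(g)\ge cT$.
\end{proposition}

\begin{proof}
We rule out the weaker inequality $S(g)\ge c\tr_gT$. Assume first that $n$ is even. Pull back a complex vector bundle over $\mathbb S^n$ with nonzero top Chern character by a map of degree~1. By the index theorem, either this bundle or the trivial one gives a twisted Dirac operator with nonzero index. Call that bundle $E$, and fix a Hermitian connection on it.

The curvature of $E$ satisfies $|R^E(X,Y)|\le C_1|X|_T|Y|_T$. For every metric $g$, the twisting term in the Lichnerowicz formula is therefore bounded by $C_2\tr_gT$, with $C_2$ independent of $g$. If $S(g)\ge c\tr_gT$ with $c>4C_2$, there are no nonzero harmonic spinors with values in $E$. This contradicts the choice of~$E$.

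If $n$ is odd, apply the same argument to $M\times\mathbb S^1$ with the form $T+dt^2$ and the metric $g+L^2dt^2$. For large $L$, the inequality $S(g)\ge c\tr_gT$ implies the corresponding inequality on the product with $c/2$ in place of~$c$.
\end{proof}

\end{document}
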